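# Potentially modular Galois representations of totally real fields are modular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional Galois representation of a totally real field which becomes modular, of regular weight, over a totally real Galois extension is already modular. This gives Serre's modularity conjecture over every totally real field in odd characteristic, apart from one exceptional image in characteristic 5. It also gives the modularity of all abelian varieties of GL₂-type over such fields, and non-solvable base change and descent for Hilbert modular forms. In particular, the Scholl representations which Li, Liu and Long proved to be potentially automorphic in their Theorems A and C are automorphic. The proof shows that the counterexamples would satisfy a trace formula, and that no tempered spectrum can satisfy such a formula.

## 1. Introduction

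Let $F$ be a totally real field. Call a continuous $\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ *modular* if it is attached to a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$. Call it *potentially modular* if $\rho|_{G_{F'}}$ is modular for some finite totally real Galois extension $F'/F$.

Li, Liu and Long [LLL] prove potential modularity for two-dimensional pieces of the Galois representations attached to noncongruence cusp forms. They obtain modularity only when $F=\mathbb Q$ or the piece is potentially reducible. The obstacle is a general one: there was no way to descend along a non-solvable extension $F'/F$. We remove it.

**Theorem A.** *Every potentially modular representation $G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ is modular.*

There is no hypothesis on $F$, on $\ell$, or on the residual representation.

**Theorem B (Serre's conjecture over totally real fields).** *Let $\ell$ be odd, and let $\bar\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb F}_\ell)$ be continuous, irreducible and totally odd. If $\ell=5$ and $\sqrt5\in F$, assume that the projective image is not $\mathrm{PGL}_2(\mathbb F_5)$. Then $\bar\rho$ is the reduction of a modular representation.*

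For $\ell=2$ and in the excluded case, Theorem A reduces the conjecture to the existence of a potentially modular lift. We do not address that question.

**Theorem C.**

1. *Every irreducible, regular, totally odd, weakly compatible system of rank two over $F$ is modular. In particular, every elliptic curve and every abelian variety of $\mathrm{GL}_2$-type over $F$ is modular.*
2. *Regular algebraic cuspidal representations of $\mathrm{GL}_2(\mathbb A_F)$ admit base change to every finite totally real extension $F'$. If $F'/F$ is Galois, every Galois-invariant such representation over $F'$ is a twist of a base change from $F$.*
3. *The representations $\eta_\ell$ ($\ell\in\mathcal L$) of [LLL, Theorem A] are automorphic for every totally real $F$. The Scholl representations $\rho_{n,\ell}$ of [LLL, Theorem C] are automorphic for every $n$.*

### Previous results

For $F=\mathbb Q$, Theorems A and B follow from the work of Khare–Wintenberger and Kisin [KW, Ki2]. Their induction needs a base case supplied by discriminant bounds. It has recently been pursued for real quadratic fields, notably $\mathbb Q(\sqrt{13})$ [Q13]. (I have not seen the preprint *Serre modularity over real quadratic fields* cited in arXiv:2612.01949.)

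For general $F$, the strongest results I know towards Theorem A assume residual modularity or reducibility:

- Dieulefait [Di2] proves it when $\ell\ge7$ and $\bar\rho$ is modular, with irreducible non-dihedral restriction to $F(\mu_\ell)$.
- Dotto–Thorne [DT] treat many ordinary residually reducible representations, extending [SW, Pan].

Potential modularity itself is known very generally [BLGGT, Sn, Th]. The published results on modularity of all elliptic curves over totally real fields of a given degree cover degrees $2$ and $3$, and degree $4$ when $\sqrt5\notin F$ [FLS, DNS, Box]. Non-solvable base change from $\mathbb Q$ is due to Dieulefait [Di1]. The automorphy of $\rho_{n,\ell}$ was known for $n\le6$ [LLL].

### The method

Fix $F'$, and consider all representations of $G_F$ that are modular over $F'$ but not over $F$. Sum their Frobenius traces over each weight and level.

1. Taylor–Wiles patching shows that these sums satisfy the same congruences between weights and levels as true Hecke traces (§3). A new connectedness argument excludes Eisenstein congruences (§4).
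2. The sums are integers of controlled size. A Diophantine argument of Borel–Dwork type then forces a formula of Eichler–Selberg shape, with unknown coefficients in place of class numbers (§5).
3. In the true trace formula, the main term of the class numbers comes from the trivial representation. Our family is tempered, so the circle method shows that its coefficients are smaller by a power. Such coefficients are too small to produce a non-empty discrete spectrum (§6).

Approaching non-solvable descent through a trace formula was proposed by Getz [Get]. The role of the trivial representation is as in Altuğ's work on Beyond Endoscopy [Alt]. Other borrowed ideas are credited where they occur.

The main external inputs are stated in §2.1, §3.1, §4.1 and §6.2. We apply patching and Pan's local–global compatibility to character twists of de Rham representations, and explain in each case why the twist is harmless.

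## 2. Automorphic conventions

In §§2–6 all totally real fields have even degree. We write $\varepsilon$ for the cyclotomic character, $\tau$ for embeddings, and $x^k=\prod_\tau\tau(x)^{k_\tau}$.

### 2.1. Hilbert representations

We must allow weights of mixed parity. A *Hilbert representation* of weight $k\in\mathbb Z_{\ge0}^{[E:\mathbb Q]}$ over a totally real field $E$ is a cuspidal $\pi$ with central character of finite order, such that $\pi_\tau$ is the discrete series of weight $k_\tau+2$. Put $V_k=\bigotimes_\tau \mathrm{Sym}^{k_\tau}$.

Fix $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$. By Chevalley's theorem on units, there is a continuous character $\chi$ of $\mathbb A_{E,f}^\times$ with $\chi(x)=\iota(x^{k/2})$ for totally positive $x\in E$, and $\chi(z)=z_\ell^{k/2}$ near $1$. It is unique up to Hecke characters of finite order. We call
$$\Pi=\iota\pi_f\otimes V_k^\vee\otimes(\chi\circ\det)$$
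an *avatar* of $\pi$. Its central character $\zeta$ has finite order. We use the following standard facts.

**(A1)** Let $D/E$ be the quaternion algebra ramified exactly at infinity. The avatars are the infinite-dimensional irreducible subrepresentations of $C(D^\times\backslash D_f^\times,\overline{\mathbb Q}_\ell)$ that have finite-order central character, are smooth away from $\ell$, and are locally algebraic for $\mathrm{SL}_2(E\otimes\mathbb Q_\ell)$. Hence the set of avatars is independent of $\iota$, and each local factor has an invariant norm.

**(A2)** The representation $\pi$ is tempered. There is an irreducible $\rho_\Pi:G_E\to \mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ of determinant $\zeta\varepsilon^{-1}$, satisfying local–global compatibility at every finite place. At $w\mid\ell$ this means that $\rho_\Pi|_{G_w}$ is a twist of a regular de Rham representation, and $\Pi_w$ is the same twist of the associated locally algebraic representation.

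Indeed, $\rho_\Pi$ exists because $\Pi$ occurs in completed cohomology. Over any suitable CM quadratic extension, a twist of $\pi$ is regular algebraic and conjugate self-dual, so [Car] applies; see also [Pat].

We call the $\rho_\Pi$ and their reductions *automorphic*. When the $k_\tau$ have equal parity, the $\rho_\Pi$ are twists of modular representations, and every modular representation is a twist of one of them.

**(A3)** Automorphy satisfies base change and descent in solvable totally real extensions.

### 2.2. Representations automorphic over $F'$

Let $F'/F$ be totally real and Galois, with group $\Gamma$. Let $\mathcal E$ be the set of intermediate fields $E$ with $\mathrm{Gal}(F'/E)$ solvable. For a finite place $v$ of $F$, the fixed field $E_v$ of a decomposition group lies in $\mathcal E$, and has a place with completion $F_v$.

An *$F'$-representation* is an irreducible admissible representation $\pi$ of $\mathrm{GL}_2(\mathbb A_F)$, with central character a Hecke character of finite order, whose place-by-place base change to each $E\in\mathcal E$ is a Hilbert representation. It is tempered. Its avatars are defined as above.

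**Lemma 2.1.** *Local–global compatibility gives a bijection between avatars of $F'$-representations and representations $\rho$ of $G_F$ such that $\rho|_{G_{F'}}$ is automorphic.*

*Proof.* Given $\rho$, its restriction to each $E\in\mathcal E$ is automorphic by (A3). Its local components therefore define an avatar of an $F'$-representation.

Conversely, an avatar gives compatible representations $\rho_E$ for $E\in\mathcal E$. The irreducible $\rho_{F'}$ extends over every Sylow subgroup of $\Gamma$, so it extends to a representation $\rho'$ of $G_F$. Then $\rho_E=\rho'\otimes\alpha_E$ for a unique character $\alpha_E$ of $\mathrm{Gal}(F'/E)$.

These characters are compatible with restriction and conjugation, so they define a class function $\alpha$ on $\Gamma$. By Brauer's theorem $\alpha$ is a virtual character. It has norm $1$ and degree $1$, so it is a linear character. Take $\rho=\rho'\otimes\alpha$. ∎

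## 3. Congruences between weights and levels

### 3.1. Patching

Let $\mathcal O$ be a sufficiently large $\ell$-adic coefficient ring, with uniformizer $\varpi$. Call $\bar\rho:G_E\to \mathrm{GL}_2(\mathcal O/\varpi)$ *large* if:

- it is absolutely irreducible on $G_{E(\mu_\ell)}$;
- for $\ell=2$, its image is non-solvable;
- for $\ell=5$, its projective image is neither $\mathrm{PSL}_2(\mathbb F_5)$ nor $\mathrm{PGL}_2(\mathbb F_5)$.

Fix such a $\bar\rho$ and a totally odd determinant $\delta=\zeta\varepsilon^{-1}$, with $\zeta$ of finite order. Fix a finite set $S$ of finite places containing the $\ell$-adic and ramified ones. Let $R_w$ be the local lifting ring with determinant $\delta$. All representations of $K_w=\mathrm{GL}_2(\mathcal O_{E_w})$ in this section have central character $\zeta_w$.

For $w\nmid\ell$, a *type* is a finite-dimensional smooth representation of $K_w$, and a *component* is the closure of an irreducible component of $\operatorname{Spec}R_w[1/\ell]$. A component is *Steinberg* if its generic monodromy is non-zero.

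For $w\mid\ell$, a *type* is a finite sum of representations $s\otimes V_k^\vee\otimes(\chi\circ\det)$ with $s$ smooth. A *component* is an irreducible component of the locus where a fixed twist is potentially semistable of fixed regular weight and inertial type [Ki3].

All components at a given place have the same dimension. For a type $\sigma$ and a component $X$, put $m(\sigma,X)=\dim\mathrm{Hom}_{K_w}(\sigma,\Pi_w)$, computed at a generic point of $X$. For given $\sigma$ this vanishes for all but finitely many $X$.

An automorphic lift is pure. It therefore lies on exactly one tuple $X=(X_w)_{w\in S}$ of components, and has the generic multiplicities. Call such a tuple *automorphic*. Let $R_E$ be the global deformation ring with determinant $\delta$ and ramification in $S$, and let $R_E(X)$ be the quotient cut out by $X$.

The Taylor–Wiles–Kisin method gives the following.

**(P1)** We have $R_E=(\widehat\bigotimes R_w\,\widehat\otimes\, B)/(a_1,\dots,a_g)$, where $B$ is a power series ring over the odd archimedean lifting rings and $\dim (X\times\operatorname{Spec}B)\ge g+1$. In particular $\dim R_E(X)\ge1$.

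**(P2)** If $X$ is automorphic, then $R_E(X)$ is finite over $\mathcal O$. Moreover $R_E(X)[1/\ell]$ is reduced, and all its points are automorphic.

**(P3)** Suppose $S$ contains a place $u$ with $Nu\equiv1 \pmod\ell$ at which $\bar\rho$ is unramified with distinct Frobenius eigenvalues. Replace $K_u$ by a sufficiently small open subgroup. Then there are a ring $B'$ of the same shape as $B$, an integer $c\geq1$, and an exact functor
$$M(\sigma)=M_\infty\widehat\otimes\,\sigma$$
from finite $\mathcal O$-modules with continuous $\prod K_w$-action to finite $\widehat\bigotimes R_w\,\widehat\otimes\, B'$-modules, with the following property. If $\sigma$ is a lattice in a type, every associated prime of $M(\sigma)$ is the generic point of $X\times\operatorname{Spec}B'$ for an automorphic $X$. At each such point the stalk is a vector space of dimension $c\,m(\sigma,X)$ over the residue field.

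See [Ki4, §2], [GK] and [EGS, §6] for odd $\ell$, and [KW, II, §§4, 9], [Pas, §3] and [Tu, §4] for $\ell=2$. When $\ell=2$ one works over the invariants of the twisting action, and $c$ is a power of $2$. Some of these sources assume that $\ell$ splits or that the weights are algebraic. The construction uses neither assumption: $M$ is defined on all continuous $\sigma$, and its support is determined from (A2) and the dimensions of Kisin's rings.

### 3.2. Automorphic tuples form a product

At $w\mid\ell$, call a type *cuspidal* if it is smooth and its constituents occur only in supercuspidal representations. Call a component *cuspidal* if it has weight $k=0$ and supercuspidal inertial type.

**Lemma 3.1.** *Let $w\mid \ell$.*

1. *Every smooth $\mathcal O[K_w]$-module of finite length is a quotient of a lattice in a cuspidal type.*
2. *Every type is contained in a type whose semisimplified reduction equals that of a cuspidal type.*

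*Proof.* We adapt a device of Emerton–Paškūnas [EP]. Take $\beta=\left(\begin{smallmatrix}0&1\\ b&0\end{smallmatrix}\right)$ with $b$ a uniformizer. Let $Z$ be the centre of $K_w$, and let $U$ be a deep term of the Iwahori filtration.

Given $j\ge1$, choose $U$ deep enough and an additive character $\psi_0$ such that $\psi(1+x)=\psi_0(\operatorname{tr}\beta x)$ is a character of $U$ of order $\ell^j$. It is trivial on $Z\cap U$. Each non-trivial power of $\psi$ contains a ramified simple stratum, so occurs only in supercuspidal representations [BH, §14].

Put $C=U/\ker\psi$. Then $\mathrm{Ind}_{ZU}^{K_w}(\zeta\otimes\mathcal O[C]/(\sum_{g\in C}g))$ is a lattice in a cuspidal type, and it surjects onto $\mathrm{Ind}_{ZU}^{K_w}\zeta/\ell^j$. This proves (1).

For (2), take $\sigma\subset\mathrm{Ind}_{ZU}^{K_w}\sigma$. Since $U$ is pro-$\ell$, this has the same reduction as $\dim\sigma$ copies of $\mathrm{Ind}_{ZU}^{K_w}\zeta\psi$. ∎

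Fix a *pattern*: for each $w\in S$ prime to $\ell$, specify whether $X_w$ is to be Steinberg. Call a tuple *allowed* if it has this pattern. Assume that some allowed tuple is automorphic. For $w\mid\ell$, let $\mathcal Z_w$ be the set of components occurring in allowed automorphic tuples.

**Proposition 3.2.** *In the setting of (P3), each $\mathcal Z_w$ contains all cuspidal components. Every allowed tuple with $X_w\in\mathcal Z_w$ for all $w\mid\ell$ is automorphic.*

The proof counts cycles as in [Ki4, GK]. A related mixing statement for $\ell\ge7$ is proved by a different method in [Di2].

*Proof.* **Step 1.** Let $X$ be an allowed automorphic tuple, and let $W$ be a set consisting of at most one $\ell$-adic place. We show that the components at the other $\ell$-adic places can be replaced by cuspidal ones, preserving automorphy.

Choose a lattice $\sigma\otimes\sigma'$ in a type having positive multiplicity on $X$, where $\sigma'$ is the factor at those other places. Let $X_0$ be the part of $X$ at the places carrying $\sigma$. Choose a function $h$ on the product of the lifting rings at these places that is non-zero on $X_0$, and zero on every other tuple where $\sigma$ has positive multiplicity.

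By (P3), $h$ acts non-trivially on $M(\sigma\otimes\sigma')$, hence on $M(\sigma\otimes\sigma'/\varpi^j)$ for some $j$. By Lemma 3.1(1) and exactness, it acts non-trivially on $M(\sigma\otimes\sigma'')$ for some cuspidal $\sigma''$. Now apply (P3) again.

**Step 2.** Let $X$ be the tuple produced by Step 1. Let $X'$ be any allowed tuple that agrees with $X$ on $W$ and is cuspidal at the other $\ell$-adic places.

There is a solvable totally real extension $E''/E$, split at $W$ and preserving largeness, over which $X$ and $X'$ restrict into the same tuple $X''$. Indeed, we may make $\bar\rho$, $\zeta$ and the inertial types trivial at the places of $S\setminus W$. The unramified locus, the Steinberg locus and the non-ordinary Barsotti–Tate locus are then each irreducible [Ki1, Gee, Ki2].

The tuple $X''$ is automorphic by base change. The ring $R_E(X')$ is finite over $R_{E''}(X'')$, hence over $\mathcal O$. By (P1) it has a point in characteristic zero; this is the lifting argument of [KW]. That point is automorphic by (P2) and (A3).

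Thus $X'$ is automorphic. Taking $W=\emptyset$ proves the first assertion.

**Step 3.** By the theory of types [Hen], there is a virtual type $\sigma^\ell$ at the places prime to $\ell$ whose multiplicity is positive on allowed components and zero on the others. For Steinberg components one uses twists of $\mathrm{St}-1$. Let $Z^\ell$ be the resulting effective cycle, multiplied by $c[\operatorname{Spec}B']$. Put
$$Z_w(\sigma_w)=\sum_{X\in\mathcal Z_w}m(\sigma_w,X)[X],\qquad \Delta(\sigma)=\prod_{w\mid\ell}Z_w(\sigma_w)\times Z^\ell-\operatorname{cycle}M(\sigma\otimes\sigma^\ell).$$
The cycle $\Delta(\sigma)$ is effective, and it records exactly the tuples that violate the proposition.

By Step 2, $\Delta(\sigma)=0$ if all but one of the $\sigma_w$ are cuspidal. By exactness, the reduction modulo $\varpi$ of the cycle of $M(\sigma\otimes\sigma^\ell)$ depends only on $\bar\sigma^{\rm ss}$. Fixing cuspidal types at all places but $w$, we deduce that the reduction of $Z_w(\sigma_w)$ depends only on $\bar\sigma_w^{\rm ss}$.

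Hence the reduction of $\Delta(\sigma)$ depends only on the $\bar\sigma_w^{\rm ss}$. By Lemma 3.1(2), any $\sigma$ is contained in a $\sigma'$ for which this reduction is zero. Effectivity gives $\Delta(\sigma')=0$, and so $\Delta(\sigma)=0$. ∎

### 3.3. The measure

Let $F'/F$ be as in §2.2, and let $\bar\rho$ be a representation of $G_F$ whose restriction to $G_{F'}$ is large. We do not assume that $\bar\rho$ is automorphic over $F$.

Fix $\delta$, $S$, and a tuple $Y$ of components at the places of $S$ prime to $\ell$. Let $\Sigma$ be the set of points $\rho$ of $R_F$ that lie on $Y$ and are automorphic over $F'$. For $T\in R_F$ and a type $\sigma$ of $K_\ell=\prod_{v\mid \ell}K_v$, put
$$L_T(\sigma)=\sum_{\rho\in\Sigma}m(\sigma,\rho)\,T(\rho).$$

**Proposition 3.3.** *This sum is finite. There is a bounded $\ell$-adic measure $\mu_T$ on $K_\ell$ such that $L_T(\sigma)=\int\operatorname{tr}\sigma\,d\mu_T$ for all types $\sigma$. Moreover, $L_1$ factors through the Grothendieck group of representations modulo $\varpi$.*

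*Proof.* Assume $\Sigma\neq\emptyset$. Enlarge $S$ by a place $u$ as in (P3) that splits in $F'$, imposing the unramified component there. The tuple $Y$ defines a pattern over each $E\in\mathcal E$. For $v\mid\ell$, let $\mathcal Z_v$ and $Z_v$ be the objects of §3.2 for the field $E_v$ at its place with completion $F_v$.

*Description of $\Sigma$.* By (A3), the local components of each $\rho\in\Sigma$ lie in the $\mathcal Z_v$.

Conversely, let $X\in\prod_{v\mid\ell}\mathcal Z_v$. Base change from $E_v$ and conjugation by $\Gamma$ show that $X_v$ restricts into a member of $\mathcal Z_w$ at every place $w\mid v$ of $F'$. By Proposition 3.2, $(X,Y)$ restricts into an automorphic tuple over $F'$.

So $R_F(X,Y)$ is finite over $\mathcal O$, and all its points in characteristic zero belong to $\Sigma$. Its generic fibre is reduced, by (P2) and the injectivity of restriction to $F'$ on $H^1(\mathrm{ad}^0\rho)$. Thus the equations $\mathbf a=(a_1,\dots,a_g)$ of (P1) for $F$ cut out these points transversally on $X\times Y\times\operatorname{Spec}B$.

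*A perfect complex.* In the functor $M$ for $E_v$, fix cuspidal types with non-zero cycles at the other $\ell$-adic places, and fix the virtual type $\sigma^\ell$ elsewhere. This gives a difference $N_v$ of two exact functors of $\sigma_v$. By Proposition 3.2 its cycle is $Z_v(\sigma_v)\times C_v$, where $C_v$ is a fixed non-zero effective cycle in the remaining variables.

Choose functions $\mathbf y_v$ of those variables which, together with $\varpi$, form a system of parameters on all of the finitely many components that can occur in them. Put
$$N=\widehat{\bigotimes}_{v\mid\ell}N_v\ \widehat\otimes\ \mathcal O(Y)\ \widehat\otimes\ B.$$
Let $\Lambda$ be the completed group algebra of $K_\ell$ with central character $\zeta$. Each term of the virtual functor $N$ is exact, so is given by a projective pseudocompact $\Lambda$-module. Form its Koszul complex on $(\mathbf a,\mathbf y)$.

On a simple module $\bar\sigma$, this complex has finite-dimensional homology. Indeed, by Lemma 3.1(1) the support of each term of $N(\bar\sigma)$ lies over cuspidal tuples $X$, and $R_F(X,Y)$ is finite for these. The minimal model of each Koszul complex is therefore a bounded complex of finitely generated projective $\Lambda$-modules, on which $T$ acts up to homotopy.

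*Its trace.* Write the action of $T$ by matrices over $\Lambda$, and take the alternating sum of their diagonal entries. This Hattori–Stallings trace lifts to a measure on $K_\ell$. The integral of $\operatorname{tr}\sigma$ against it is the alternating trace of $T$ on the Koszul homology of $N(\sigma)[1/\ell]$.

At each point, the Euler characteristic of the Koszul complex is the intersection multiplicity with the cycle of $N(\sigma)$. By transversality, the alternating trace is therefore $L_T(\sigma)\prod_v\deg(\mathbf y_v|C_v)$. The product is a fixed positive integer, which gives $\mu_T$.

For $T=1$ we have the Euler characteristic of a perfect complex, which can be computed modulo $\varpi$. ∎

## 4. Excluding Eisenstein congruences

**Theorem 4.1.** *Let $p\ge5$ split completely in $F$. Let $\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_p)$ be continuous, totally odd and almost everywhere unramified, with $\varepsilon\det\rho$ of finite order. Suppose that for each $v\mid p$, $\rho|_{G_v}$ is irreducible and is a twist of a regular de Rham representation. If $\bar\rho$ is reducible or automorphic, then $\rho$ is automorphic.*

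In the reducible case, [SW] and [Pan] need the field cut out by $\bar\rho$ to be abelian over $\mathbb Q$, in order to bound a Selmer group. Lemma 4.2 makes that bound unnecessary.

### 4.1. Results of Pan

Put $d=[F:\mathbb Q]$. Let $S$ consist of the $p$-adic places and $s$ others. Assume that $\delta$ is unramified outside $p$. At each of the $s$ places, assume that $Nv\equiv1\pmod p$ and that $\bar\rho^{\rm ss}|_{G_v}$ is trivial.

Let $R$ be the pseudo-deformation ring of $\bar\rho$ on $G_{F,S}$ with determinant $\delta$. Let $R^1$ be the quotient on which inertia at the $s$ places has trace $2$. Let $\mathbb T$ be the corresponding Hecke algebra of completed cohomology for $D^\times$, a quotient of $R^1$. Assume $\mathbb T\ne0$. The following results of [Pan] have no abelian hypothesis.

1. Every component of $\operatorname{Spec}\mathbb T$ has dimension at least $1+2d$ (§3).
2. Suppose $\bar\rho^{\rm ss}=1\oplus\bar\chi$. Let $\mathfrak q\ni p$ be a one-dimensional prime of $\mathbb T$ such that $\rho(\mathfrak q)$ is irreducible, non-dihedral, and trivial on $G_v$ at the $s$ places. Then every component of $\operatorname{Spec}R^1$ through $\mathfrak q$ lies in $\operatorname{Spec}\mathbb T$ (Theorem 4.1.7; Ribet's lemma supplies the required non-split lattice).
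3. If $\bar\rho$ is irreducible, then $\operatorname{Spec}R^1=\operatorname{Spec}\mathbb T$ after a suitable solvable totally real base change in which $p$ splits (§8 and Proposition 9.0.5).
4. If $\rho$ is a point of $\mathbb T[1/p]$ that is irreducible at all $v\mid p$, its eigenspace contains the completed tensor product of the Banach representations attached to the $\rho|_{G_v}$ (§3.5).

Pan deduces classicality from (4) because these Banach representations have locally algebraic vectors in the regular de Rham case. The $p$-adic local Langlands correspondence commutes with twisting. So for twists of such representations, (4) and (A1) give automorphy in our sense.

### 4.2. Two lemmas

**Lemma 4.2.** *If $\bar\rho^{\rm ss}=1\oplus\bar\chi$, then $\operatorname{Spec}R$ is, up to nilpotents, cut out by $r$ equations in the spectrum of a complete local domain of dimension $r+1+2d$, for some $r$.*

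*Proof.* Let $A$ classify lifts of $1\oplus\bar\chi$ with determinant $\delta$ that send a fixed complex conjugation to $\mathrm{diag}(1,-1)$. The diagonal torus grades $A$, and $R$ is its degree-zero part [WE, §2].

Put $h=h^1(G_{F,S},\mathbb F_p)$, $e=h^2(G_{F,S},\bar\chi^{-1})$ and $e'=h^2(G_{F,S},\bar\chi)$. Obstruction theory and the Euler characteristic formula give a minimal graded presentation of $A$:

| degree | generators | relations (some possibly zero) |
|---|---|---|
| $0$ | $a_1,\dots,a_h$ | $h-1$ |
| $1$ | $b_1,\dots,b_{d+e}$ | $e$ |
| $-1$ | $c_1,\dots,c_{d+e'}$ | $e'$ |

The degree-zero part of the power series ring is generated by the $a_i$ and the entries of the matrix $x=(b_ic_j)$, subject only to $\operatorname{rank}x\le1$.

Write the relations of degree $\pm1$ as $g(a,x)\,b=0$ and $c\,g'(a,x)=0$. Here $g$ has size $e\times(d+e)$ and $g'$ has size $(d+e')\times e'$. By minimality their entries lie in the maximal ideal. Thus $R$ is defined by the $h-1$ relations of degree zero together with
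$$\operatorname{rank}x\le1,\qquad g(a,x)\,x=0,\qquad x\,g'(a,x)=0.$$

Now treat $g,g'$ as matrices of independent variables, and consider over $\mathcal O$
$$W=\{(g,x,g'):\operatorname{rank}x\le1,\ gx=0,\ xg'=0\}.$$
Every $g$ kills a non-zero column $b$, and every $g'$ is killed by a non-zero row $c$. So $W$, including its locus $x=0$, is the birational image of the vector bundle
$$\{([b],[c],g,x,g'):gb=0,\ cg'=0,\ x\in\langle bc\rangle\}$$
over $\mathbb P^{d+e-1}\times\mathbb P^{d+e'-1}$. Hence $W$ is irreducible of relative dimension $u+2d-1$, where $u$ is the number of entries of $g$ and $g'$.

The reduced coordinate ring of $W\times\mathbb A^h$ is a graded domain. Its completion at the origin is therefore a domain, of dimension $u+h+2d$. We recover $\operatorname{Spec}R$ by imposing $g=g(a,x)$, $g'=g'(a,x)$ and the relations of degree zero. These are $u+h-1$ equations. ∎

**Lemma 4.3.** *For every totally odd $\bar\chi$, some twist of $1\oplus\bar\chi$ is the semisimplified reduction of a modular representation.*

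*Proof.* Let $\psi$ be the Teichmüller lift of $\bar\chi$. Choose $\eta$ of finite order with $\eta$ and $\eta\psi$ both ramified. The Eisenstein series $\mathsf E$ of parallel weight $p$ attached to $(\eta\psi,\eta)$ has integral coefficients and zero constant terms at infinity.

The theta series of an ideal of $F(\mu_p)$ has weight $(p-1)/2$. It is $\equiv1 \pmod p$, because $\mu_p$ acts freely on non-zero vectors. Square it, and multiply its translates under totally positive units modulo squares. Doing this on each component gives a Hilbert modular form $H\equiv1 \pmod p$ of weight prime to $p$.

The Rankin–Cohen bracket of $\mathsf E$ and $H$ of order $(1,\dots,1)$ is a cusp form. Its coefficients are congruent to a fixed unit times $N\mathfrak a\cdot c(\mathfrak a,\mathsf E)$. It thus defines a linear functional on the cuspidal Hecke algebra modulo $\varpi$ that is multiplicative on products of distinct good $T_v$.

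By Chebotarev, each $T_v$ equals infinitely many other $T_{v'}$ in this finite ring. So the functional is a ring homomorphism, and it gives the required eigenform. ∎

### 4.3. Proof of Theorem 4.1

If $\bar\rho$ is irreducible, use (3), (4) and (A3).

Otherwise take $\rho_0$ from Lemma 4.3. Twist so that $\rho$ and $\rho_0$ have reduction $1\oplus\bar\chi$ and the same determinant. After solvable base change with $p$ split, both are points of $R^1$, and $\rho_0$ is a point of $\mathbb T$. A further cyclic extension of large odd degree, split at $p$ and inert at the $s$ places, ensures that $d>2s+1$.

Call a closed subset of $\operatorname{Spec}R^1$ *good* if it maps into the Hecke spectrum over some solvable totally real extension in which $p$ splits. Classical points are dense in the Hecke spectrum, so this containment persists under further such extensions.

Let $V$ be good, of dimension at least $2d-s$. Impose $p=0$, and $\operatorname{tr}\mathrm{Frob}_v=2$ at the $s$ places. The result has dimension at least $2d-2s-1>d$.

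In characteristic $p$, the reducible locus has dimension at most $d$, by class field theory. So does the dihedral locus, which comes from anticyclotomic characters of the CM field cut out by $\bar\chi$. Hence $V$ contains a one-dimensional prime $\mathfrak q\ni p$ outside both loci, with finite unipotent image at the $s$ places.

The traces of $\rho(\mathfrak q)$ are non-constant, so its projective image is infinite. It therefore stays irreducible and non-dihedral on open subgroups. After a base change killing its finite local images, (2) shows that every component through $\mathfrak q$ is good. In particular, every component containing $V$ is good.

By (1), some component is good. By Lemma 4.2, $\operatorname{Spec}R^1$ is cut out by $r+s$ equations in a complete local domain of dimension $r+1+2d$. Grothendieck's connectedness theorem [SGA2, XIII.2.1] joins any two components by a chain whose successive intersections have dimension at least $2d-s$.

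So all components are good. Now (4) and (A3) show that $\rho$ is automorphic. ∎

## 5. A trace formula for the counterexamples

### 5.1. The family

Suppose Theorem A is false. By solvable descent we may take $d=[F:\mathbb Q]$ even. After a twist, Lemma 2.1 gives a non-automorphic $F'$-representation $\pi^0$ whose weights have equal parity. Its base change to $F'$ is not CM, since otherwise the counterexample would be induced from an algebraic Hecke character.

Let $S_0$ consist of the places above $2$ and those where $\pi^0$ ramifies. Choose a sufficiently large prime $p>\max(5,|\Gamma|)$, prime to $S_0$, that splits completely in $F'$ and in every quadratic extension of $F$ unramified outside $S_0\cup\infty$. Fix $\iota_p:\mathbb C\simeq\overline{\mathbb Q}_p$.

Let $\mathcal C$ be the set of $F'$-representations, up to finite-order twist, whose mod $p$ Galois representation is irreducible and not automorphic.

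**Lemma 5.1.**

1. *$\pi^0\in\mathcal C$.*
2. *For $\pi\in\mathcal C$, the projective mod $p$ image of $G_{F'}$ contains $\mathrm{PSL}_2(\mathbb F_p)$. In particular $\pi_{F'}$ has no self-twist.*
3. *An $F'$-representation that is supercuspidal at all $v\mid p$ lies in $\mathcal C$ if and only if it is not automorphic.*

*Proof.* (1) For large $p$ the residual image of $\pi^0$ contains $\mathrm{SL}_2(\mathbb F_p)$ [Dim]. For completely split $p\ge5$, every regular de Rham lift of a modular representation that is irreducible on $G_{F(\mu_p)}$ is modular [Ki4, HT]. So residual automorphy would make $\pi^0$ automorphic.

(2) An image of order prime to $p$ lifts to a totally odd Artin representation, and is then automorphic by [PS]. So Dickson's classification gives the claim for $G_F$. It holds for $G_{F'}$ because $p>|\Gamma|$.

(3) This is Theorem 4.1. ∎

Choose a non-square unit $u_0\in\mathbb Z_p^\times$. At each $v\mid p$, let $\psi$ be a character of order $p$ of the pro-$p$ Iwahori subgroup $U_v$, constructed as in Lemma 3.1 with $\beta^2=pu_0$. Let $\mathfrak m_1$ be the conductor of $\pi^0$, and put $\mathfrak m_0=p\mathfrak m_1$. Define
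$$\sigma^0=\bigotimes_{v\mid p}\mathrm{Ind}_{U_v}^{K_v}\Big(\bigoplus_{j=1}^{p-1}\psi^j\Big)\ \otimes\ \mathbb C[\mathrm{GL}_2(\mathcal O_F/\mathfrak m_1)].$$
This representation of $\mathrm{GL}_2(\mathcal O_F/\mathfrak m_0)$ has an integer-valued character.

**Lemma 5.2.** *Let $\pi$ be an $F'$-representation such that, at each $v\mid p$, a twist of $\pi_v$ contains some $\psi^j\neq1$. Then its mod $\ell$ representation is large over $F'$ for all $\ell\nmid2p$. The same holds for $\ell=2$ if $\pi$ is a local twist of an unramified representation at each finite place outside $S_0$ and $p$.*

*Proof.* By [BH], the parameter of $\pi_v$ is induced from a character $\theta$ of the ramified extension $\mathbb Q_p(\sqrt{pu_0})$, and $\theta/\theta^c$ is non-trivial on wild inertia. So modulo $\ell\ne p$, inertia at $v$ acts irreducibly, with projective image of order divisible by $p$. Since $F'(\mu_\ell)$ is unramified at $p$, this settles odd $\ell$.

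Let $\ell=2$, and suppose the representation is induced from $F(\sqrt{pa})$. This field is unramified outside $S_0$, $p$ and $\infty$, and has completion $\mathbb Q_p(\sqrt{pu_0})$ at every $v\mid p$. Then $F(\sqrt a)$ is unramified outside $S_0\cup\infty$ and inert above $p$, contrary to the choice of $p$.

So the projective image is a non-abelian simple group $\mathrm{SL}_2(\mathbb F_{2^j})$. Its order exceeds $|\Gamma|$, so it does not shrink over $F'$. ∎

### 5.2. The spectral side

Put $K=\mathrm{GL}_2(\widehat{\mathcal O}_F)$ and $K^1=\mathrm{SL}_2(\widehat{\mathcal O}_F)$. Let $n=q_1\cdots q_j$, with $j\ge0$, be a product of totally positive elements $q_i\equiv1\pmod{\mathfrak m_0}$, each of prime norm not dividing $6N\mathfrak m_0$. Put
$$\Omega_n=\{g\in M_2(\widehat{\mathcal O}_F):\det g=n\},$$
and give each coset of $K^1$ mass $1$. Let $h_n=1_{\Omega_{q_1}}*\dots*1_{\Omega_{q_j}}$, with $h_1=1_{K^1}$.

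A *test function* is a function $f=h_n\phi$ on $\Omega_n$, where $\phi$ is a class function on $\mathrm{GL}_2(\mathcal O_F/\mathfrak m)$ for some $\mathfrak m$ prime to $Nn$. Put $f_n=h_n\operatorname{tr}\sigma^0$. Call $f$ *special* if it is the product of $\operatorname{tr}\sigma^0_p$ and a function of the components away from $p$.

Let $P_k(t)$ be the trace on $V_k$ of a matrix of trace $t$ and determinant $n$, and put $U_k=n^{-k/2}P_k$. These form a basis of the polynomial functions on $F\otimes\mathbb C$. Define $\Theta(f,P)$, linearly in the polynomial $P$, by
$$\Theta(f,U_k)=\sum_{\pi\in\mathcal C\text{ of weight }k}\operatorname{tr}\pi(f).$$
Each term is invariant under finite-order twists, because $n$ is totally positive. The next proof shows that the sum is finite.

**Proposition 5.3.** *Let $\ell\nmid Nn$, and fix the prime-to-$\ell$ factor $f^\ell$ of a test function. Assume one of the following:*

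- *$\ell=p$ and $\iota=\iota_p$;*
- *$\ell\nmid 2p$ and $f^\ell$ is special;*
- *$\ell=2$ and $f^\ell=f_n^\ell$.*

*For a class function $\varphi=\sum_i\phi_i\cdot P^{(i)}(\operatorname{tr})$ on the $\ell$-component of $\Omega_n$, with $\phi_i$ locally constant and $P^{(i)}$ polynomial, put $\Theta(\varphi)=\sum_i\Theta(f^\ell\phi_i,P^{(i)})$. Then, identifying $\mathbb C$ with $\overline{\mathbb Q}_\ell$:*

1. *$|\Theta(\varphi)|_\ell\le C\sup|\varphi|_\ell$, with $C$ independent of $\varphi$.*
2. *If $n=1$, then $\Theta(\varphi)$ is a fixed finite linear combination of values of $\varphi$ at elements of finite order. For odd $\ell$ these orders are prime to $\ell$.*

*Proof.* **Reduction to Proposition 3.3.** The projective representations that contribute are unramified outside a fixed finite set $S$, which we take to contain the places above $2$. Their lifting obstructions lie in the finite group $H^2(G_{F,S},\pm1)$. By Tate's theorem $H^2(G_F,\mathbb Q/\mathbb Z)=0$, we can enlarge $S$ so that every contributing class has an avatar unramified outside $S$.

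Let $\Xi$ be the group of finite-order characters of $G_{F,S}$. The groups $\Xi/\Xi^2$ and $\Xi[2]$ are finite. Let $\zeta$ run through representatives of $\Xi/\Xi^2$. By Lemma 5.1(2), each class then has exactly $|\Xi[2]|$ such avatars.

These avatars have bounded level away from $\ell$. Since they are automorphic over $F'$, only finitely many $\bar\rho$ and tuples $Y$ occur. For fixed $Y$, the function $T(\rho)=\operatorname{tr}\Pi^\ell(f^\ell)$ is a constant times a product of Frobenius traces at the $q_i$. So it lies in $R_F[1/\ell]$, and it is constant when $n=1$.

For $\ell=p$, we sum Proposition 3.3 over the non-automorphic $\bar\rho$. These are large over $F'$ by Lemma 5.1(2).

For $\ell\neq p$, only representations as in Lemma 5.2 have non-zero trace. By Lemma 5.1(3), our sum is the sum for $F'/F$ minus the sum for the trivial extension $F/F$. Proposition 3.3 applies to both.

**Fourier inversion.** Fix $\zeta,\bar\rho,Y$, and take $\varphi=\phi\cdot P_k(\operatorname{tr})$. For an irreducible type $\sigma=s\otimes V_k^\vee\otimes(\chi\circ\det)$, put $a_\sigma=\chi(n_\ell)\int\phi\operatorname{tr}s$. Since $\chi(n)=n^{k/2}$, the contribution to $\Theta(\varphi)$ is a fixed multiple of $\sum_\sigma a_\sigma L_T(\sigma)$.

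By orthogonality of the smooth characters $\operatorname{tr}s$, the function
$$\tilde\varphi(g)=\sum_\sigma a_\sigma\operatorname{tr}\sigma(g^{-1})$$
is supported on the central translates of $\{\det g=n\}$. It has central character $\zeta^{-1}$. On $\{\det g=n\}$ it equals a fixed constant times $\sum_{z}\zeta(z)\varphi(zg)$, where $z$ runs over the central elements of $K_\ell$ with $z^2=1$.

This last formula is linear in $\varphi$ and does not involve $k$. So $\sup|\tilde\varphi|_\ell\ll\sup|\varphi|_\ell$ for all $\varphi$. The contribution is $\int\tilde\varphi(g^{-1})\,d\mu_T$, which proves (1).

For (2), $L_1(\sigma)$ is a linear combination of values of the Brauer character of $\bar\sigma$. These are values of $\operatorname{tr}\sigma$ at elements of order prime to $\ell$. Now use the formula for $\tilde\varphi$. ∎

**Corollary 5.4.** *We have $\Theta(f_1,1)>0$. Uniformly in $k$ and in finite-dimensional smooth representations $\sigma$ of $K$,*
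$$\sum_{\pi\in\mathcal C\text{ of weight }k}\dim\mathrm{Hom}_{K^1}(\sigma,\pi)\ll\dim\sigma\,\dim V_k.$$

*Proof.* Let $k^0$ be the weight of $\pi^0$. Replace the $p$-factor of $f_1$ by the characteristic function of a deep principal congruence subgroup, and use $U_{k^0}$. The value of $\Theta$ is then positive, since $\pi^0$ contributes.

Both this function and $\operatorname{tr}\sigma^0_p$ are positive at $1$ and vanish at the other elements of order prime to $p$. Proposition 5.3(2) gives the first assertion.

For the second, every $\sigma$ embeds in $\sigma^0\otimes\sigma^{0\vee}\otimes\sigma$. So it suffices to bound $\Theta(f_1\operatorname{tr}\sigma,U_k)$ for irreducible $\sigma=\bigotimes_\ell\sigma_\ell$.

Every irreducible mod $\ell$ representation of $\mathrm{SL}_2(\mathcal O_F\otimes\mathbb Z_\ell)$ is the reduction of some $V_{k'}$. For odd $\ell$, Proposition 5.3(2) therefore lets us replace $\sigma_\ell\otimes V_k$ by a sum of representations $V_{k'}$ of the same total dimension, without changing $\Theta$.

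Do this first at $p$, then at the other odd primes. Only $\sigma_2$ remains, and Proposition 5.3(2) for $\ell=2$ gives the bound. ∎

### 5.3. The geometric side

Let $\mathcal B_n=\{t\in\mathcal O_F:|\tau(t)|\le2\sqrt{\tau(n)}\text{ for all }\tau\}$.

**Theorem 5.5.**

1. *For special $f$ there are unique numbers $\nu_t(f)$ such that $\Theta(f,P)=\sum_{t\in\mathcal B_n}\nu_t(f)P(t)$ for all $P$.*
2. *If $f$ is special, $\ell\nmid2pNn$, and $\Phi$ is locally constant on $\mathcal O_F\otimes\mathbb Z_\ell$, then $\nu_t(f\cdot\Phi(\operatorname{tr}))=\Phi(t)\nu_t(f)$.*
3. *Put $c_n(t)=\nu_t(f_n)$. For every $\mathfrak m$ prime to $Nn$ and every function $\Phi$ on $\mathcal O_F/\mathfrak m$,*
$$\Theta(f_n\cdot\Phi(\operatorname{tr}),P)=\sum_{t\in\mathcal B_n}c_n(t)\Phi(t)P(t).$$

*Proof.* (1) We may assume that $f$ is integer-valued. Use the coordinates $x_i=\mathrm{Tr}_{F/\mathbb Q}(\omega_it)$, where $(\omega_i)$ is a basis of $\mathcal O_F$. We first record three properties of $L(P)=\Theta(f,P)$.

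*Rationality.* Let $P\in\mathbb Q[x]$. By Lemma 5.1(3), $\iota L(P)$ is a sum over the $\ell$-adic representations that are automorphic over $F'$ and not over $F$. By (A1) and (A2), neither this set nor the summands depend on $\iota$. Hence $L(P)\in\mathbb Q$.

*Integrality.* Let $f$ have level $\mathfrak m$. For any $\ell$, the function $f$ acts on $(\Pi\otimes V_k)^{K^1(\mathfrak m)}$ as $n^{k/2}\pi(f)$. Applying (A1) over the fields $E_v$ gives $\Pi$ an invariant norm. Integral matrices preserve the standard lattice in $V_k$. So $[K^1:K^1(\mathfrak m)]\,n^{k/2}\operatorname{tr}\pi(f)$ is $\ell$-integral.

Every $P\in\mathbb Z[x]$ is a combination of the $P_k$ with algebraic integer coefficients. Thus $L(\mathbb Z[x])\subset C^{-1}\mathbb Z$ for some integer $C$.

*Size.* Corollary 5.4 gives $L(U_k)\ll\dim V_k$. The $U_k$ are orthonormal for the Sato–Tate measure on the real box defining $\mathcal B_n$. Hence
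$$|L(P)|\ll(1+\deg P)^{O(1)}\sup_{\rm box}|P|.$$

Now split $f$ into pieces according to the class of the trace modulo $3^{2j}$. Each piece has the three properties above. Consider one piece, on whose support $x_i\equiv x_i^0\pmod{3^{2j}}$.

By the pigeonhole principle there are integers $u_i\ne0$ and $w_i$, of absolute value at most $3^j$, with $u_ix_i^0\equiv w_i\pmod{3^{2j}}$. Put $y_i=u_ix_i-w_i$. For a monomial $y^\alpha$ of degree $N$, the size bound and Proposition 5.3(1) give
$$|L(y^\alpha)|\ll N^{O(1)}(A3^j)^N,\qquad |L(y^\alpha)|_3\ll3^{-2jN},$$
where $A$ depends only on $F$ and $n$. Choose $j$ with $3^j>A$. Since $L(y^\alpha)\in C^{-1}\mathbb Z$, it must vanish for large $N$.

So $L$ is a distribution supported at the point $t\in F$ where all $y_i$ vanish. By Proposition 5.3(1) it is a bounded $3$-adic measure, so it is a multiple of evaluation at $t$.

Summing the pieces, $L$ is a finite combination of evaluations at points of $F$. To locate such a point $t$, apply $L$ to powers of an affine function, multiplied by a fixed polynomial vanishing at the other points but not at $t$. Integrality forces $t\in\mathcal O_F$, and the size bound forces $t$ into the box.

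(2) Approximate $\Phi$ uniformly on $\mathcal O_F\otimes\mathbb Z_\ell$ by polynomials $P^{(i)}$. By Proposition 5.3(1), we have $\ell$-adically
$$\Theta(f\cdot\Phi(\operatorname{tr}),P)=\lim_i\Theta(f,P^{(i)}P)=\sum_t\nu_t(f)\Phi(t)P(t).$$

(3) We may assume $\Phi=\prod_\ell\Phi_\ell$. The same approximation removes $\Phi_p$, leaving a special function. Part (2) removes the other odd factors. The approximation at $2$, now permitted by Proposition 5.3, removes $\Phi_2$. ∎

## 6. No tempered family has such a trace formula

We derive a contradiction from Corollary 5.4 and Theorem 5.5.

Let $Q\to\infty$. By Chebotarev, choose a set $\mathcal Q$ of $\gg Q/\log Q$ totally positive elements $q\equiv1\pmod{\mathfrak m_0}$ whose norms are distinct primes in $[Q,2Q]$, split completely in $F'$. After multiplying by units, $\tau(q)\asymp Q^{1/d}$ for all $\tau$.

Write $\mathbb E_q$ for the average over $\mathcal Q$. Write $\mathbb E_n$ for the average over $n=q_1q_2q_3q_4$, with independent $q_i\in\mathcal Q$. Thus $Nn\asymp Q^4$.

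### 6.1. Expanding the spectral side

Fix $\mathfrak m$ prime to the norms of the $q$, with $N\mathfrak m\le Q^{O(1)}$. Choose representatives $\sigma$ of the irreducible representations of $\mathrm{GL}_2(\mathcal O_F/\mathfrak m)$ up to twist.

Decompose $\bigoplus_\pi\pi^{K^1(\mathfrak m)}$, summed over $\pi\in\mathcal C$ of weight $k$, into irreducible representations of $K$. Let $I_{\sigma,k}$ index the constituents of the form $\sigma\otimes(\eta_i\circ\det)$. By Corollary 5.4,
$$|I_{\sigma,k}|\ll\dim\sigma\,\dim V_k.\tag{6.1}$$

By the unit theorem, $\eta_i$ extends to a unitary Hecke character with bounded archimedean parameters of sum zero. Put
$$\pi_i=\pi\otimes\eta_i^{-1},\qquad z_i(q)=\lambda_{\pi_i}(q)\,\eta_{i,\infty}(q)^{-1},\qquad z_i(n)=\prod_{a=1}^4z_i(q_a),$$
where $\lambda$ is the unitarily normalized Hecke eigenvalue. Then
$$\Theta(h_n\phi,U_k)=(Nn)^{1/2}\sum_\sigma\Big(\sum_{i\in I_{\sigma,k}}z_i(n)\Big)\mathop{\rm avg}_{\det g=n}\phi(g)\operatorname{tr}\sigma(g).\tag{6.2}$$
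If $\omega_\sigma$ is the central character of $\sigma$, temperedness and unitarity give
$$|z_i(q)|\le2,\qquad \overline{z_i(q)}=\omega_\sigma(q)z_i(q),\qquad |z_i(q)|^2=1+\lambda_{\mathrm{Ad}\,\pi}(q).\tag{6.3}$$
Put $G(i,j)=\mathbb E_q\,z_i(q)\overline{z_j(q)}$. For any finite multiset $I$ of indices,
$$\mathbb E_n\Big|\sum_{i\in I}z_i(n)\Big|^2=\sum_{i,j\in I}G(i,j)^4.\tag{6.4}$$

### 6.2. A saving from automorphy over $F'$

We use the automorphic large sieve [DK, TZ] in the following form. Let $\mathcal F$ be a set of unitary cuspidal representations of $\mathrm{GL}_m(\mathbb A_{F'})$, $m\le3$, with normalized central characters and analytic conductor at most $Q^A$. Then $|\mathcal F|\le Q^{O(1)}$. Moreover, if $N$ is a sufficiently large fixed power of $Q$,
$$\sum_{\Pi\in\mathcal F}\Big|\sum_{N\mathfrak a\le N}b_{\mathfrak a}\lambda_\Pi(\mathfrak a)\Big|^2\le Q^{o(1)}N\sum|b_{\mathfrak a}|^2,$$
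where $\mathfrak a$ is prime to the conductors.

Identify each $q$ with a chosen prime of $F'$ above it, and suppose the members of $\mathcal F$ are tempered and unramified there. We claim that for a large integer $J=J(A,F')$ and any $|a_q|\le1$,
$$\sum_{\Pi\in\mathcal F}|\mathbb E_q\,a_q\lambda_\Pi(q)|^{2J}\le Q^{o(1)}.\tag{6.5}$$
Let $e_J$ be the $J$-th elementary symmetric function of the numbers $a_q\lambda_\Pi(q)$. Newton's identities give $|\sum_q a_q\lambda_\Pi(q)|^J\ll|e_J|+|\mathcal Q|^{J/2}$. Applying the large sieve to $e_J$ proves (6.5).

**Lemma 6.1.** *For $N\mathfrak m$ and $k$ bounded by a fixed power of $Q$, and $J$ large enough,*
$$\mathbb E_n\Big|\sum_{i\in I_{\sigma,k}}z_i(n)\Big|^2\le Q^{o(1)}|I_{\sigma,k}|^{2-2/J}.$$

*Proof.* The base changes of the $\pi_i$ to $F'$ are cuspidal and tempered, with conductor $Q^{O(1)}$.

Each occurs for at most $Q^{o(1)}$ indices $i$. Indeed, by Lemma 5.1(2) the projective representation of $G_{F'}$ has trivial centralizer, so it determines the class of $\pi$. Hence the base change determines $\pi_i$ up to a character of $\Gamma$. Also, local multiplicities of $K_v$-types are absolutely bounded [Cas, Han].

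Fix $j$, and apply (6.5) with $a_q=\overline{z_j(q)}/2$. The factor $\eta_{i,\infty}(q)^{-1}$ has the form $\exp(\sqrt{-1}\,s_i\cdot x_q)$, with $s_i$ and $x_q$ bounded. Expanding the exponential and using Minkowski's inequality removes it. We obtain $\sum_i|G(i,j)|^{2J}\le Q^{o(1)}$.

Hölder's inequality and (6.4) finish the proof. ∎

### 6.3. The coefficients are small

**Proposition 6.2.** *We have $\ \mathbb E_n\sum_t|c_n(t)|^2\le Q^{6-1/J+o(1)}$.*

For comparison, class numbers would give about $Q^6$.

*Proof.* Write $e(x)=\exp(2\pi\sqrt{-1}\,\mathrm{Tr}_{F/\mathbb Q}x)$ and $\hat c_n(\xi)=\sum_tc_n(t)e(\xi t)$. Let $\mathfrak d$ be the different. By Parseval, we must bound the integral of $|\hat c_n|^2$ over $F_\infty/\mathfrak d^{-1}$.

Put $B=Q^{1/d}/2$. By Minkowski's theorem, every $\xi$ can be written as $a/b+\beta$ with
$$0\ne b\in\mathcal O_F,\qquad a\in\mathfrak d^{-1},\qquad|\tau(b)|\le B,\qquad|\beta_\tau|\ll(B|\tau(b)|)^{-1}.$$
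There are $O(Q)$ such $b$. Each has $|Nb|<Q$, and so is prime to $Nn$.

Fix $b$. Put $\mathfrak m=b\mathfrak m_0$ and $\kappa_\tau=(\log Q)^2B/|\tau(b)|$. Then
$$N\mathfrak m\prod_\tau\kappa_\tau\le Q^{1+o(1)}.\tag{6.6}$$
Expand $e(\beta t)$ in the basis $U_k$. Since $|\beta_\tau|\sqrt{\tau(n)}\ll B/|\tau(b)|$, Taylor's formula shows that the coefficients with some $k_\tau>\kappa_\tau$ decay superexponentially. By (6.1) and (6.2), their total contribution is smaller than any power of $Q^{-1}$.

Apply Theorem 5.5(3) with $\Phi(t)=e(at/b)$. Up to this negligible error,
$$\hat c_n(a/b+\beta)=(Nn)^{1/2}\int u_n(g,g_\infty)\operatorname{tr}\sigma^0(g)\,e(a\operatorname{tr}g/b)\,e(\beta\sqrt n\operatorname{tr}g_\infty).$$
The integral is for the invariant probability measure on $\{g\in \mathrm{GL}_2(\mathcal O_F/\mathfrak m):\det g=n\}\times \mathrm{SU}(2)^d$, and
$$u_n(g,g_\infty)=\sum_{\sigma,\ k\le\kappa}\Big(\sum_{i\in I_{\sigma,k}}z_i(n)\Big)\operatorname{tr}\sigma(g)\operatorname{tr}V_k(g_\infty).$$

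Modulo a prime power $v^j$, at most $(j+1)(Nv)^{2j}$ matrices have given trace and determinant. The Sato–Tate density is bounded. So the distribution of $(\operatorname{tr}g,\sqrt n\operatorname{tr}g_\infty)$ on $\mathcal O_F/b\times F_\infty$ has density at most $Q^{o(1)}(Nn)^{-1/2}$, relative to uniform probability times Lebesgue measure. Plancherel's theorem and Cauchy–Schwarz now give
$$\sum_{a\bmod b\mathfrak d^{-1}}\int|\hat c_n(a/b+\beta)|^2d\beta\le Q^{2+o(1)}\|u_n\|_2^2+O(1).\tag{6.7}$$

The terms of $u_n$ are orthogonal. The mean square of $\operatorname{tr}\sigma$ on $\{\det g=n\}$ is at most the number of self-twists of $\sigma$. This is $Q^{o(1)}$, since self-twists are quadratic.

For the same reason, $\sum_\sigma(\dim\sigma)^2\le Q^{o(1)}(N\mathfrak m)^3$. Hence (6.1) and (6.6) give $\sum_{\sigma,k}|I_{\sigma,k}|^2\le Q^{3+o(1)}$. Counting conjugacy classes shows that there are at most $Q^{2+o(1)}$ pairs $(\sigma,k)$. By Lemma 6.1 and Hölder's inequality,
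$$\mathbb E_n\|u_n\|_2^2\le Q^{o(1)}\sum_{\sigma,k}|I_{\sigma,k}|^{2-2/J}\le Q^{3(1-1/J)+2/J+o(1)}=Q^{3-1/J+o(1)}.$$
Insert this in (6.7) and sum over the $O(Q)$ values of $b$. ∎

### 6.4. The coefficients cannot be small

Choose a prime $r\asymp Q^{2-1/(3J)}$ that splits completely in $F$, and a place $\mathfrak r\mid r$. For a character $\theta$ of $\mathbb F_r^\times$, let $\phi_\theta$ be the character of the principal series $\mathrm{Ind}(\theta\otimes1)$ of $\mathrm{GL}_2(\mathcal O_F/\mathfrak r)$. Put
$$S_\theta(n)=(Nn)^{-1/2}\,\Theta(f_n\phi_\theta,1).$$

**Lemma 6.3.** *If $\theta$ is even and $\theta^2\ne1$, then $S_\theta(n)\ll r$ and $\mathbb E_n|S_\theta(n)|^2\gg r$.*

*Proof.* Apply (6.2) with $\mathfrak m=\mathfrak m_0\mathfrak r$, choosing $\mathrm{Ind}(\theta\otimes1)^\vee$ as a representative at $\mathfrak r$. This representation is irreducible and has no self-twist. Since $n\equiv1\pmod{\mathfrak m_0}$, the averages in (6.2) are bounded non-negative integers independent of $n$. Therefore
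$$S_\theta(n)=\sum_{i\in I}z_i(n)$$
for a multiset $I$ of size $\Theta(f_1\phi_\theta,1)$. Each class in $\mathcal C$ contributes $O(1)$ indices.

We show that $|I|\asymp r$. Modulo $r$, the principal series has constituents $\mathrm{Sym}^j$ and $\mathrm{Sym}^{r-1-j}$ on $\mathrm{SL}_2(\mathbb F_r)$, with $j$ even. By Proposition 5.3(2),
$$|I|=a(j)+a(r-1-j),$$
where $a(j)=\Theta(f_1,U_k)$ for the weight $k$ equal to $j$ at one embedding $\tau$ and $0$ elsewhere.

By Kronecker's theorem, each $t\in\mathcal B_1\setminus\{\pm2\}$ has $\tau(t)=2\cos\alpha$, with $\alpha\in(0,\pi)$ a rational multiple of $\pi$. Its contribution to $a(j)$ is $c_1(t)\sin((j+1)\alpha)/\sin\alpha$. Thus, on even $j$,
$$a(j)=\gamma\,(j+1)+(\text{a periodic function of mean zero}),\qquad \gamma=c_1(2)+c_1(-2).$$
Since $a(j)\ge0$ and $a(0)>0$, we must have $\gamma>0$. So $|I|\asymp r$, which gives the upper bound.

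For $i\in I$, the value $\omega_\sigma(q)=\theta(q)^{-1}$ does not depend on $i$. By (6.3), every $G(i,j)$ is real. So (6.4) is at least $\sum_iG(i,i)^4$.

Finally, the adjoint lifts of the $\pi_{F'}$ are cuspidal on $\mathrm{GL}_3$, and they are distinct for distinct classes in $\mathcal C$. Applying (6.5) to them and using (6.3), we find $G(i,i)\ge1/2$ for all but $Q^{o(1)}$ indices. ∎

**Lemma 6.4.** *If $n$ is not a square in $F$, then*
$$\frac1{r-1}\sum_\theta|S_\theta(n)|^2\ll\frac{1}{rQ^{2}}\sum_t|c_n(t)|^2.$$

*Proof.* On matrices of determinant $n$,
$$\phi_\theta(g)=\sum_{\alpha\in\mathbb F_r^\times,\ \alpha+n/\alpha=\operatorname{tr}g}\theta(\alpha)\ +\ r\,\theta(\operatorname{tr}g/2)\,1_Z(g),$$
where $1_Z$ is the indicator of the matrices that are scalar modulo $\mathfrak r$.

Let $t\in\mathcal B_n$. Since $t^2\ne4n$, the pair $(t,n)$ defines a regular semisimple class $\gamma_t$ in $\mathrm{GL}_2(F_{\mathfrak r})$. Let $w_t$ be the ratio of the orbital integrals of $1_Z$ and $1_{K_{\mathfrak r}}$ on this class.

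The second integral is the sum of the indices $[\mathcal O_{\max}^\times:\mathcal O'^\times]$ over the chain of orders $\mathcal O'$ containing $\gamma_t$. The first is the same sum with the smallest order omitted. Successive indices grow by a factor of at least $r-1$, so $0\le w_t\le1/(r-1)$.

Restrict $1_Z-w_t1_{K_{\mathfrak r}}$ to matrices whose trace is sufficiently close to $t$. All orbital integrals of the resulting function vanish, and hence so do its traces in irreducible representations. By Theorem 5.5(1) and (2), $\nu_t(f_n1_Z)=w_tc_n(t)$. It follows that
$$\Theta(f_n\phi_\theta,1)=\sum_{\alpha\in\mathbb F_r^\times}\theta(\alpha)D(\alpha),\qquad |D(\alpha)|\le3\sum_{t\equiv\alpha+n/\alpha\ (\mathfrak r)}|c_n(t)|,$$
with $D(\alpha)$ independent of $\theta$.

Each class modulo $\mathfrak r$ contains $O(Q^2/r)$ elements of $\mathcal B_n$, and each $t$ occurs for at most two $\alpha$. Orthogonality in $\theta$ and Cauchy–Schwarz finish the proof, since $Nn\asymp Q^4$. ∎

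**Proof of Theorem A.** Average $|S_\theta(n)|^2$ over $n$ and over the $\asymp r$ characters $\theta$ of Lemma 6.3. By that lemma, the average is $\gg r$.

The element $n$ is a square only if the $q_i$ pair off, which has probability $Q^{-2+o(1)}$. So squares contribute at most $r^2Q^{-2+o(1)}=o(r)$.

By Lemma 6.4 and Proposition 6.2, the other $n$ contribute at most
$$r^{-1}Q^{4-1/J+o(1)}=Q^{2-2/(3J)+o(1)}=o(r).$$
This is a contradiction, so there is no counterexample $\pi^0$. ∎

## 7. Proofs of Theorems B and C

**Theorem B.** If $\bar\rho|_{G_{F(\mu_\ell)}}$ is reducible, then $\bar\rho$ is dihedral and its modularity is classical. Otherwise, under the stated condition at $5$, $\bar\rho$ has a lift of weight two that is potentially modular [Sn]. Apply Theorem A to this lift.

**Theorem C(1).** Such a system is potentially modular by [BLGGT, Theorem 5.4.1], so Theorem A applies. The system attached to an abelian variety of $\mathrm{GL}_2$-type over a totally real field is regular and totally odd. It is irreducible by Faltings's theorem and oddness.

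**Theorem C(2).** The compatible system of a Hilbert modular form satisfies the hypotheses of (1) over any totally real extension. This gives base change.

For descent, the projective representation of an invariant form over $F'$ extends to $G_F$. By Tate's theorem it lifts to $\mathrm{GL}_2$. After a twist, the restriction of this lift to $G_{F'}$ differs from the original representation by a character of finite order. Apply Theorem A.

**Theorem C(3).** The proof of [LLL, Theorem A] shows that $\eta_\ell$ is modular over a totally real Galois extension. So it is modular.

For the second assertion, recall from [LLL, §5] that $\rho_{n,\ell}$ is the sum of the representations
$$\rho^{new}_{m,\ell}=\mathrm{Ind}_{G_{\mathbb Q(\mu_m)}}^{G_{\mathbb Q}}\sigma_{m,\ell},\qquad m\mid n,\ m>1.$$
If $\sigma_{m,\ell}$ is potentially reducible, automorphy is proved there.

Otherwise, [LLL, §5.6] shows that $\sigma_{m,\ell}$ is a finite twist of the restriction of a representation of $G_{\mathbb Q(\mu_m)^+}$, which is potentially modular for a suitable $\ell$. By Theorem A this representation is modular. Quadratic base change and abelian automorphic induction show that $\rho^{new}_{m,\ell}$ is automorphic. Compatibility gives the result for every $\ell$. ∎
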